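\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Positive scalar curvature and the systole of spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $S^3/\Gamma$ be a spherical space form with $\Gamma \neq 1$, and let $g$ be a metric on $S^3/\Gamma$ with scalar curvature at least $6$. We show that the systole of $g$ is at most $16\pi^2 \, |\Gamma|^{-1/2}$. Hence, only finitely many space forms carry such a metric with systole above a given positive number. Similar estimates hold for closed orientable three-manifolds with torsion in the fundamental group, and for a class of manifolds of dimension at most $7$. On the lens spaces $L(p,q)$ with $q$ fixed, we obtain the optimal rate $p^{-1}$. On other lens spaces, we construct metrics with systole of order $p^{-\sqrt{3}/2}$, and we show that this rate is optimal among torus-invariant metrics.
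\end{abstract}
\maketitle

\section{Introduction}

Our starting point is an estimate for the length of the boundary of a surface.

\begin{theorem}
\label{surface}
Let $\Lambda>0$. Consider a compact, connected, orientable Riemannian surface $\Sigma$ with Gaussian curvature $K$. Assume that $\partial \Sigma$ is non-empty, with geodesic curvature $\kappa$ and outward unit normal $\eta$. Suppose that a smooth function $\psi$ satisfies
\[-2 \, \Delta \psi - |\nabla \psi|^2 + 2K \geq \Lambda\]
in $\Sigma$ and $\langle \nabla \psi,\eta \rangle + \kappa > 0$ along $\partial \Sigma$. Then $\Sigma$ is a disk, and
\[|\partial \Sigma| \leq 8\pi^2 \, \Lambda^{-\frac{1}{2}}.\]
\end{theorem}

The Gauss-Bonnet theorem bounds $|\partial \Sigma|$ in terms of a positive lower bound for $\langle \nabla \psi,\eta \rangle + \kappa$ (compare \cite{Ambrozio}). In our application no such lower bound is available. Instead, we attach a flat cylinder to $\Sigma$ and apply the Gauss-Bonnet theorem along a family of equidistant curves. Arguments of this type appear in \cite{Gromov-Lawson}, \cite{Pogorelov}, and \cite{Castillon}, and they underlie the monotonicity formula of Brendle and Hung \cite{Brendle-Hung}.

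We next turn to lens spaces. Given coprime integers $p \geq 3$ and $q$, consider the lattice
\[\mathcal{L} = \mathbb{Z}^2 + \mathbb{Z} \, \Big ( \frac{1}{p},\frac{q}{p} \Big ) \subset \mathbb{R}^2.\]
A vector $c = (c_1,c_2) \in \mathcal{L}$ acts on $S^3 \subset \mathbb{C}^2$ by $(z_1,z_2) \mapsto (e^{2\pi i c_1} z_1,e^{2\pi i c_2} z_2)$. The quotient is the lens space $L(p,q)$, and its fundamental group is $\mathcal{L}/\mathbb{Z}^2$. We write $\sys(g)$ for the systole of a metric $g$, that is, the length of a shortest non-contractible closed curve. The scalar curvature of $g$ is denoted by $R$.

\begin{theorem}
\label{lens}
Let $p \geq 3$ and $\Lambda>0$. Suppose that a metric $g$ and a smooth function $\varphi$ on $L(p,q)$ satisfy
\[-2 \, \Delta \varphi - |\nabla \varphi|^2 + R \geq \Lambda.\]
Then, for every $c \in \mathcal{L}$, the homotopy class of $c$ contains a closed curve of length at most $8\pi^2 \, \Lambda^{-\frac{1}{2}} \, (|c_1|+|c_2|)$. Moreover,
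\[\Lambda \, \sys(g)^2 \leq \frac{128\pi^4}{p}.\]
\end{theorem}

In their proof of the Horowitz-Myers conjecture, Brendle and Hung \cite{Brendle-Hung} find a short curve on the boundary of a manifold as the boundary of a weighted free boundary minimal surface. We carry out their construction on both sides of a minimal Heegaard torus, which exists by a theorem of Ketover, Liokumovich, and Song \cite{KLS}. This gives two curves of bounded length on the torus with intersection number $p$. Both curves are contractible in $L(p,q)$. However, if $p$ is large, a very short non-contractible curve can be assembled from their arcs.

Every spherical space form with $\Gamma \neq 1$ is known to satisfy $\sys(g)^2 \, \inf R \leq 6\pi^2$ (see \cite{BBEN}, \cite{Chow-Wan}). This is sharp for $\mathbb{RP}^3$, but it does not take the size of $\Gamma$ into account. The question arises whether a positive lower bound for the scalar curvature forces the systole to tend to zero as $|\Gamma| \to \infty$. Under a positive lower bound for the Ricci curvature, this follows from volume comparison, which gives the rate $|\Gamma|^{-1/3}$. For scalar curvature there is no volume comparison, and to our knowledge the question has remained open. Our main result answers it.

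\begin{theorem}
\label{space.form}
Let $M$ be a closed, connected three-manifold whose fundamental group $\Gamma$ is finite and non-trivial. If $g$ is a metric on $M$ with $R \geq 6$, then
\[\sys(g) \leq 16\pi^2 \, |\Gamma|^{-\frac{1}{2}}.\]
\end{theorem}

There are only finitely many spherical space forms with a fundamental group of given order. We therefore obtain a finiteness theorem which requires no bound on the volume or the diameter.

\begin{corollary}
Let $\ell>0$. Up to diffeomorphism, only finitely many closed, connected three-manifolds with finite fundamental group admit a metric with $R \geq 6$ and $\sys(g) \geq \ell$.
\end{corollary}

The estimate persists under connected sums, and it has a counterpart in higher dimensions.

\begin{theorem}
\label{torsion}
Let $(M,g)$ be a closed, connected, orientable three-manifold with $R \geq \Lambda > 0$. Suppose that $\gamma \in \pi_1(M)$ has finite order $m \geq 3$. Then one of the elements $\gamma,\hdots,\gamma^{m-1}$ is freely homotopic to a closed curve $\alpha$ with
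\[\Lambda \, |\alpha|^2 \leq \frac{128\pi^4}{m}.\]
\end{theorem}

\begin{theorem}
\label{higher}
Let $3 \leq n \leq 7$, and let $p$ be an odd prime. Let $(M,g)$ be a closed, connected, oriented $n$-manifold with $R \geq \Lambda > 0$. Suppose that $\xi \in H^1(M;\mathbb{Z}_p)$ and $\theta_1,\hdots,\theta_{n-3} \in H^1(M;\mathbb{Z})$ satisfy
\[\langle \xi \cup \beta \xi \cup \theta_1 \cup \hdots \cup \theta_{n-3},[M] \rangle \neq 0 \in \mathbb{Z}_p,\]
where $\beta$ is the Bockstein homomorphism of the extension $\mathbb{Z}_p \to \mathbb{Z}_{p^2} \to \mathbb{Z}_p$. Then there is a closed curve $\alpha$ in $M$ with $\xi(\alpha) \neq 0$ and
\[\Lambda \, |\alpha|^2 \leq \frac{128\pi^4}{p}.\]
\end{theorem}

For example, Theorem \ref{higher} applies to $L(p,q) \times T^{n-3}$ and to its connected sum with any closed oriented $n$-manifold.

The round metric on $L(p,q)$ has systole $\frac{2\pi}{p}$. One might expect that no metric with $R \geq 6$ does substantially better, but this is false. We call a metric on $L(p,q)$ torus-invariant if it is preserved by the action of the diagonal matrices in $U(2)$.

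\begin{theorem}
\label{toric}
If $q<p$ are consecutive Fibonacci numbers and $p \geq 3$, then $L(p,q)$ admits a torus-invariant metric $g$ with
\[\sys(g)^2 \, \inf R \geq \frac{1}{2} \, p^{-\sqrt{3}}.\]
Conversely, for all coprime $p \geq 3$ and $q$, every torus-invariant metric $g$ on $L(p,q)$ satisfies
\[\sys(g)^2 \, \inf R \leq 72\pi^2 \, p^{-\sqrt{3}}.\]
\end{theorem}

The inequality $\sys(g)^2 \, \inf R \leq 6\pi^2$ was proved by Bray, Brendle, Eichmair, and Neves \cite{BBEN} for three-manifolds containing an embedded projective plane. Chow and Wan \cite{Chow-Wan} recently established it for all spherical space forms with non-trivial fundamental group. Richard \cite{Richard} obtained injectivity radius bounds for three-manifolds with positive scalar curvature other than lens spaces of odd order. See \cite{LMR} for closed geodesics which may be contractible, \cite{Kazaras-Sweeney} for $S^1 \times \mathbb{RP}^3$ under a bi-Ricci curvature bound, and \cite{Gromov-Lawson}, \cite{OpenAI} for filling radius and width estimates. None of these bounds tends to zero as the fundamental group grows.

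\begin{remark}
Taking $c = (\frac{1}{p},\frac{q}{p})$ in Theorem \ref{lens}, and comparing with the round metric, we obtain
\[\frac{24\pi^2}{p^2} \leq \sup_g \big ( \sys(g)^2 \, \inf R \big ) \leq \frac{64\pi^4 \, (1+|q|)^2}{p^2}\]
on $L(p,q)$. Thus, for fixed $q$, Theorem \ref{lens} gives the optimal rate.
\end{remark}

\begin{remark}
We have not determined the optimal exponent in Theorem \ref{space.form}. By Theorem \ref{toric}, the exponent $\frac{1}{2}$ cannot be replaced by a number larger than $\frac{\sqrt{3}}{2}$. We do not know whether the second inequality in Theorem \ref{toric} holds, with some constant, for metrics without symmetry. No attempt has been made to optimize the constants.
\end{remark}

\section{Proof of Theorem \ref{surface}}

Throughout this section, $\Sigma$ and $\psi$ are as in Theorem \ref{surface}, and $g$ denotes the metric on $\Sigma$. We put $D = 2\pi \Lambda^{-\frac{1}{2}}$. The first hypothesis reads
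\begin{equation}
\label{hypothesis}
K - \Delta \psi \geq \frac{1}{2} \, |\nabla \psi|^2 + \frac{\Lambda}{2}.
\end{equation}
By the Gauss-Bonnet theorem,
\begin{equation}
\label{gauss.bonnet}
2\pi \chi(\Sigma) = \int_\Sigma (K - \Delta \psi) + \int_{\partial \Sigma} (\langle \nabla \psi,\eta \rangle + \kappa).
\end{equation}
The right hand side is positive, so $\Sigma$ is a disk. We first bound its diameter by the method of Schoen and Yau \cite{Schoen-Yau2} (see also \cite{Carlotto-Franz}).

\begin{lemma}
\label{diameter}
The diameter of $(\Sigma,g)$ is at most $D$.
\end{lemma}

\textbf{Proof.}
The metric $e^{2\psi} g$ has Gaussian curvature $e^{-2\psi} (K - \Delta \psi)$ and strictly convex boundary. Hence, any two distinct interior points are joined by a minimizing geodesic of $e^{2\psi} g$ which stays in the interior. We parametrize this curve by $g$-arclength $s \in [0,l]$. For every function $\zeta$ vanishing at $0$ and $l$, the second variation of length in the metric $e^{2\psi} g$ gives
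\[\int_0^l e^{-\psi} \, \big ( (\zeta')^2 - (K - \Delta \psi) \, \zeta^2 \big ) \, ds \geq 0.\]
We choose $\zeta = e^{\frac{\psi}{2}} f$, where $f(s) = \sin \frac{\pi s}{l}$. Then
\[e^{-\psi} \, (\zeta')^2 = \Big ( f' + \frac{1}{2} \, \psi' f \Big )^2 \leq 2 \, (f')^2 + \frac{1}{2} \, |\nabla \psi|^2 f^2.\]
In view of (\ref{hypothesis}), we obtain $4 \int_0^l (f')^2 \geq \Lambda \int_0^l f^2$. Thus $l \leq D$, and Lemma \ref{diameter} follows. \\

We need the following classical result.

\begin{theorem}[cf. F.~Fiala \cite{Fiala}; P.~Hartman \cite{Hartman}; \cite{SST}, Chapter 4]
\label{fiala}
Let $S$ be a complete, connected, non-compact Riemannian surface. Let $B_s$ denote the geodesic ball of radius $s$ about a fixed point, and let $L(s)$ be the length of $\partial B_s$. Then, for almost every $s>0$,
\[L(s) \leq \int_0^s \Big ( 2\pi - \int_{B_t} K \Big ) \, dt.\]
\end{theorem}

This combines the inequalities $L'(s) \leq 2\pi \chi(B_s) - \int_{B_s} K$, $\chi(B_s) \leq 1$, and $L(s) \leq \int_0^s L'(t) \, dt$, which hold almost everywhere (see also \cite{Castillon}, Section 1). Let $r$ denote the distance from the center of the balls. Integrating over $s \in (0,\rho)$ and using Fubini's theorem, we obtain
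\begin{equation}
\label{area}
2 \, |B_\rho| + \int_S (\rho-r)_+^2 \, K \leq 2\pi \rho^2
\end{equation}
for every $\rho>0$.

We now attach a cylinder to $\Sigma$. Near $\partial \Sigma$, write $g = dt^2 + a(x,t)^2 \, dx^2$, where $x$ is arclength along $\partial \Sigma$ and $-t$ is the distance from $\partial \Sigma$. Then $a(x,0) = 1$ and $\partial_t a(x,0) = \kappa(x)$. Extend $a$ smoothly to small positive values of $t$. Fix a smooth function $\omega: \mathbb{R} \to [0,1]$ which equals $1$ near $(-\infty,0]$ and vanishes on $[1,\infty)$. For small $\delta>0$, define
\[a_\delta(x,t) = 1 + \omega(t/\delta) \, (a(x,t)-1).\]
The metric $dt^2 + a_\delta^2 \, dx^2$ extends $g$ to a smooth, complete metric on $S = \Sigma \cup (\partial \Sigma \times [0,\infty))$. Let $r$ be the distance in $S$ from a fixed point of $\Sigma$, and let $f = (2D-r)_+$. In the remainder of this section, $C$ denotes constants independent of $\delta$.

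\begin{lemma}
\label{lower.bound}
We have $\int_S f^2 K \geq -2 \, |\Sigma| - C\delta$.
\end{lemma}

\textbf{Proof.}
On $\partial \Sigma \times [0,\infty)$, the curvature measure is $-\partial_t^2 a_\delta \, dt \, dx$. It is supported in $\{t \leq \delta\}$. Moreover, $|\partial_t^2 a_\delta| \leq C/\delta$ and $-\int_0^\infty \partial_t^2 a_\delta \, dt = \kappa(x)$. Since $|f(x,t)^2 - f(x,0)^2| \leq 4D\delta$ for $0 \leq t \leq \delta$, it follows that
\begin{equation}
\label{collar}
\int_S f^2 K \geq \int_\Sigma f^2 K + \int_{\partial \Sigma} f^2 \kappa - C\delta.
\end{equation}
Next, multiply (\ref{hypothesis}) by $f^2$ and integrate by parts over $\Sigma$. This gives
\begin{align*}
0 &\leq \int_\Sigma f^2 K - \int_{\partial \Sigma} f^2 \, \langle \nabla \psi,\eta \rangle + \int_\Sigma \Big ( 2f \, \langle \nabla f,\nabla \psi \rangle - \frac{1}{2} \, f^2 \, |\nabla \psi|^2 \Big ) \\
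&\leq \int_\Sigma f^2 K + \int_{\partial \Sigma} f^2 \kappa + 2 \int_\Sigma |\nabla f|^2.
\end{align*}
Since $|\nabla f| \leq 1$, Lemma \ref{lower.bound} follows from (\ref{collar}). \\

By Lemma \ref{diameter}, the ball $B_{2D}$ contains $\Sigma \cup (\partial \Sigma \times [0,D))$. Hence $|B_{2D}| \geq |\Sigma| + D \, |\partial \Sigma| - C\delta$. Applying (\ref{area}) with $\rho = 2D$ and using Lemma \ref{lower.bound}, we find
\[2D \, |\partial \Sigma| \leq 8\pi D^2 + C\delta.\]
Sending $\delta \to 0$ gives $|\partial \Sigma| \leq 4\pi D = 8\pi^2 \Lambda^{-\frac{1}{2}}$. Theorem \ref{surface} is proved.

\section{Proof of Theorem \ref{lens}}

Given a metric $g$ and a function $\varphi$, we write
\[\mathcal{R}(g,\varphi) = R - 2 \, \Delta \varphi - |\nabla \varphi|^2.\]
For a hypersurface with unit normal $\nu$ and mean curvature $H$, we write $\mathcal{H} = H + \langle \nabla \varphi,\nu \rangle$. On a boundary, $\nu$ is the outward normal. In dimension $3$, the mean curvature with respect to the conformal metric $e^\varphi g$ is $e^{-\frac{\varphi}{2}} \, \mathcal{H}$, and the area with respect to this metric is $\int e^\varphi$.

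The following proposition is the three-dimensional case of the slicing in \cite{Brendle-Hung}. By a meridian of a solid torus $N$ we mean a simple closed curve which is non-contractible in $\partial N$ and bounds a disk in $N$. Its homology class in $\partial N$ is unique up to sign.

\begin{proposition}[cf. S.~Brendle, P.K.~Hung \cite{Brendle-Hung}, Section 4]
\label{slice}
Let $N$ be a solid torus with $\mathcal{R}(g,\varphi) \geq \Lambda > 0$ in $N$ and $\mathcal{H} > 0$ along $\partial N$. Then $N$ has a meridian $\mu$ with
\[|\mu| \leq 8\pi^2 \, \Lambda^{-\frac{1}{2}} \qquad \text{and} \qquad \int_\mu \mathcal{H} \leq 2\pi.\]
\end{proposition}

\textbf{Proof.}
Choose a closed one-form $\Omega$ on $\partial N$ whose integral over a meridian is non-zero. The boundary of $(N,e^\varphi g)$ is strictly mean convex. By Theorem B.1 in \cite{Brendle-Hung}, there is a compact, connected, embedded, orientable, stable free boundary minimal surface $\Sigma$ in $(N,e^\varphi g)$ with $\int_{\partial \Sigma} \Omega \neq 0$.

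Let $\nu$ be a unit normal to $\Sigma$, and let $\mathbb{L}$ be the weighted Jacobi operator (see Appendix \ref{foliations}). By stability, its first eigenfunction $v>0$ satisfies $\mathbb{L} v = \lambda v$ with $\lambda \geq 0$. The boundary condition is $\langle \nabla v,\eta \rangle = h_{\partial N}(\nu,\nu) \, v$, where $h_{\partial N}$ is the second fundamental form of $\partial N$.

Put $\psi = \varphi + \log v$, and equip $\Sigma$ with the metric induced by $g$. Corollary \ref{descent} gives
\[-2 \, \Delta_\Sigma \psi - |\nabla^\Sigma \psi|^2 + 2K \geq \Lambda.\]
Since $\Sigma$ meets $\partial N$ orthogonally, $\kappa = H_{\partial N} - h_{\partial N}(\nu,\nu)$. Therefore, $\langle \nabla \psi,\eta \rangle + \kappa = \mathcal{H} > 0$ along $\partial \Sigma$. By Theorem \ref{surface}, $\Sigma$ is a disk and $|\partial \Sigma| \leq 8\pi^2 \Lambda^{-\frac{1}{2}}$. Since $\int_{\partial \Sigma} \Omega \neq 0$, the curve $\mu = \partial \Sigma$ is a meridian. The second inequality follows from (\ref{gauss.bonnet}). Proposition \ref{slice} is proved. \\

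The quotient of the Clifford torus $\{|z_1| = |z_2|\}$ is a torus $T_0 = \mathbb{R}^2/\mathcal{L}$ in $L(p,q)$. We have $H_1(T_0) = \mathcal{L}$, and the inclusion into $L(p,q)$ induces the projection $\mathcal{L} \to \mathcal{L}/\mathbb{Z}^2$. The torus $T_0$ bounds two solid tori, whose meridians have the classes $e_1 = (1,0)$ and $e_2 = (0,1)$. These classes have intersection number $\pm p$. Thus every meridian on one side meets every meridian on the other side, which means that $T_0$ is a strongly irreducible Heegaard surface.

\begin{theorem}[D.~Ketover, Y.~Liokumovich, A.~Song \cite{KLS}]
\label{heegaard}
Let $p \geq 3$. For every Riemannian metric on $L(p,q)$, the torus $T_0$ is isotopic to an embedded minimal torus.
\end{theorem}

This is a special case of Theorem 1.2 in \cite{KLS}. The other alternative in that theorem would produce an embedded projective plane, which does not exist for $p \geq 3$.

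The next lemma goes back to Hedlund \cite{Hedlund}.

\begin{lemma}
\label{division}
Let $T$ be a Riemannian two-torus, and let $c \in H_1(T)$ be non-zero. Suppose that $\alpha$ is a piecewise smooth closed curve in the class $pc$. Then, for every $\varepsilon>0$, the class $c$ contains a closed curve of length at most $\frac{|\alpha|}{p} + \varepsilon$.
\end{lemma}

\textbf{Proof.}
Let $Z$ be the covering of $T$ whose fundamental group is generated by $c$. Then $Z$ is a cylinder, and $\alpha$ lifts to a closed curve in $Z$ with winding number $p$. After a perturbation which increases the length by less than $\varepsilon$, the lift is an immersion with finitely many transverse double points. Cutting at the double points, we decompose it into simple closed curves. Each of these has winding number $-1$, $0$, or $1$, and the winding numbers add up to $p$. So at least $p$ of the curves have winding number $1$. The shortest of them projects to the required curve. \\

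We can now prove Theorem \ref{lens}. Apply Theorem \ref{heegaard} to the metric $e^\varphi g$. This gives a torus $T$, isotopic to $T_0$, along which $\mathcal{H} = 0$. Let $N_1$ and $N_2$ be the solid tori bounded by $T$. We use the isotopy to identify $H_1(T)$ with $\mathcal{L}$, so that the meridians of $N_i$ have the class $\pm e_i$.

Fix $\varepsilon \in (0,\Lambda)$. On $N_i$, choose a smooth function $f_i$ with positive outward normal derivative. If $\delta>0$ is small, the weight $\varphi + \delta f_i$ satisfies $\mathcal{R} \geq \Lambda-\varepsilon$ in $N_i$ and $\mathcal{H} > 0$ along $\partial N_i$. By Proposition \ref{slice}, there is a closed curve $\mu_i \subset T$ in the class $e_i$ with
\[|\mu_i| \leq 8\pi^2 \, (\Lambda-\varepsilon)^{-\frac{1}{2}}.\]

Let $c \in \mathcal{L}$ be non-zero. The numbers $pc_1$ and $pc_2$ are integers, and the curves $\mu_1$ and $\mu_2$ have a point in common. Starting from that point, we traverse $\mu_1$ a total of $pc_1$ times, and then $\mu_2$ a total of $pc_2$ times. The result is a closed curve in the class $pc$ of length $p \, |c_1| \, |\mu_1| + p \, |c_2| \, |\mu_2|$. By Lemma \ref{division}, the class $c$ contains a closed curve of length at most
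\[8\pi^2 \, (\Lambda-\varepsilon)^{-\frac{1}{2}} \, (|c_1|+|c_2|) + \varepsilon.\]
On a closed manifold, every free homotopy class contains a shortest curve. Letting $\varepsilon \to 0$, we obtain the first assertion.

The lattice $\mathcal{L}$ has covolume $\frac{1}{p}$, and the square $\{|c_1|+|c_2| \leq \sqrt{2/p}\}$ has area $\frac{4}{p}$. By Minkowski's convex body theorem, this square contains a non-zero vector $c \in \mathcal{L}$. Since $\sqrt{2/p} < 1$, we have $c \notin \mathbb{Z}^2$. So $c$ is non-trivial in $\pi_1(L(p,q))$, and
\[\sys(g) \leq 8\pi^2 \, \Lambda^{-\frac{1}{2}} \, \sqrt{2/p}.\]
Theorem \ref{lens} is proved.

\section{Proof of Theorem \ref{space.form}}

By Perelman's elliptization theorem (see \cite{Morgan-Tian}), we may write $M = S^3/\Gamma$, where $\Gamma \subset SO(4)$ acts freely.

\begin{lemma}
\label{cyclic}
The group $\Gamma$ has a cyclic subgroup of index at most $12$.
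\end{lemma}

\textbf{Proof.}
After conjugation in $O(4)$, we may assume that $\Gamma \subset U(2)$ (see \cite{Scott}, Section 4). The image of $\Gamma$ in $U(2)/U(1) = SO(3)$ is cyclic, dihedral, tetrahedral, octahedral, or icosahedral. Accordingly, it has a cyclic subgroup of index $1$, $2$, $4$, $6$, or $12$. The preimage of this subgroup in $\Gamma$ is a central extension of a cyclic group, hence abelian. A finite abelian subgroup of $U(2)$ which acts freely on $S^3$ is diagonalizable and embeds into $U(1)$, so it is cyclic. \\

Let $p$ be the largest order of an element of $\Gamma$. By Lemma \ref{cyclic}, $p \geq \frac{|\Gamma|}{12}$. If $p \geq 3$, then $M$ is covered by a lens space $L(p,q)$. Non-contractible curves in the covering project to non-contractible curves in $M$. Applying Theorem \ref{lens} with $\varphi=0$ and $\Lambda=6$, we obtain
\[6 \, \sys(g)^2 \leq \frac{128\pi^4}{p} \leq \frac{1536\pi^4}{|\Gamma|},\]
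which is the assertion. If $p=2$, then $\Gamma = \{\pm 1\}$ and $M = \mathbb{RP}^3$. In this case $\sys(g) \leq \pi$ by \cite{BBEN}. Theorem \ref{space.form} is proved.

\section{Proof of Theorem \ref{torsion}}

To treat connected sums, we cut along stable minimal spheres. We include a weight, which will be needed for Theorem \ref{higher}.

\begin{theorem}[W.~Meeks, S.T.~Yau \cite{Meeks-Yau}, Theorem 7]
\label{spheres}
Let $Y$ be a closed Riemannian three-manifold. There are finitely many maps from $S^2$ to $Y$ with pairwise disjoint images which generate $\pi_2(Y)$ as a $\pi_1(Y)$-module, and each of which minimizes area in its homotopy class. Each map is either an embedding or a double covering of an embedded projective plane.
\end{theorem}

\begin{proposition}
\label{decomposition}
Let $Y$ be a closed, connected, orientable three-manifold with $\mathcal{R}(g,\varphi) \geq \Lambda > 0$. Then $Y$ is a connected sum of spherical space forms $Y_1,\hdots,Y_k$ and copies of $\mathbb{RP}^3$ and $S^2 \times S^1$, with the following property. If $\gamma \in \pi_1(Y_j)$ has order $m \geq 3$, then one of the elements $\gamma,\hdots,\gamma^{m-1}$ is freely homotopic in $Y$ to a closed curve $\alpha$ with $\Lambda \, |\alpha|^2 \leq \frac{128\pi^4}{m}$.
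\end{proposition}

\textbf{Proof.}
Apply Theorem \ref{spheres} to the metric $e^\varphi g$, and cut $Y$ along the images of the resulting maps. Since $Y$ is orientable, the spheres are two-sided and the projective planes are one-sided. We obtain compact pieces $X_1,\hdots,X_k$, each with an immersion into $Y$. Their boundary components are stable minimal spheres with respect to $e^\varphi g$. Let $Y_j$ be obtained from $X_j$ by attaching a ball to each boundary component. Then $Y$ is the connected sum of the manifolds $Y_j$ and of copies of $\mathbb{RP}^3$ and $S^2 \times S^1$.

We claim that $\pi_2(Y_j) = 0$. Consider the pinching map $Y \to Y_j$. It is the inclusion on a slightly smaller copy of $X_j$, and it sends the rest of $Y$ into a contractible set formed by balls and arcs joining them. This map is surjective on $\pi_2$, because every sphere in $Y_j$ can be pushed off the attached balls. It also annihilates the generators of $\pi_2(Y)$ from Theorem \ref{spheres}. The claim follows.

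Let $\varepsilon \in (0,\Lambda)$ and $\ell_0 = (128\pi^4/(\Lambda-\varepsilon))^{\frac{1}{2}}$. Proposition \ref{capping} provides a metric $\hat{g}$ and a weight $\hat{\varphi}$ on $Y_j$ with $\mathcal{R}(\hat{g},\hat{\varphi}) \geq \Lambda-\varepsilon$. Since
\[(-4\Delta + R) \, e^{\frac{\hat{\varphi}}{2}} = \mathcal{R}(\hat{g},\hat{\varphi}) \, e^{\frac{\hat{\varphi}}{2}} > 0,\]
the operator $-4\Delta + R$ is positive, and so is the conformal Laplacian $-8\Delta + R$. Thus $Y_j$ admits a metric of positive scalar curvature, and therefore it is not aspherical (see \cite{Gromov-Lawson}, Section 8). As $\pi_2(Y_j) = 0$, the group $\pi_1(Y_j)$ must be finite. By elliptization, $Y_j$ is a spherical space form.

Now let $\gamma \in \pi_1(Y_j)$ have order $m \geq 3$. The covering of $Y_j$ associated with $\langle \gamma \rangle$ is a lens space whose fundamental group has order $m$. By Theorem \ref{lens}, one of $\gamma,\hdots,\gamma^{m-1}$ is represented by a closed curve in $(Y_j,\hat{g})$ of length at most $\ell_0/\sqrt{m}$. By Proposition \ref{capping}, this curve lies in a collar neighborhood of $X_j$, and the immersion of this neighborhood into $Y$ does not increase its length. Only finitely many free homotopy classes are involved, so we may let $\varepsilon \to 0$. Proposition \ref{decomposition} follows. \\

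To prove Theorem \ref{torsion}, apply Proposition \ref{decomposition} with $Y = M$ and $\varphi=0$. In a free product, every element of finite order is conjugate into one of the factors. Since $m \geq 3$, the element $\gamma$ is conjugate into one of the groups $\pi_1(Y_j)$. Theorem \ref{torsion} follows.

\section{Proof of Theorem \ref{higher}}

We first descend to dimension $3$ by the slicing method of Schoen and Yau \cite{Schoen-Yau1}, in the weighted form used in \cite{Brendle-Hung}. The restrictions of $\xi$ and $\theta_i$ to submanifolds are denoted by the same symbols.

\begin{lemma}
\label{three.dimensional.slice}
For each $d \in \{3,\hdots,n\}$, there are a closed, connected, oriented submanifold $M_d \subset M$ of dimension $d$ and a smooth function $\varphi_d$ on $M_d$ such that $\mathcal{R}(g|_{M_d},\varphi_d) \geq \Lambda$ and
\[\langle \xi \cup \beta \xi \cup \theta_1 \cup \hdots \cup \theta_{d-3},[M_d] \rangle \neq 0.\]
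\end{lemma}

\textbf{Proof.}
We start with $M_n = M$ and $\varphi_n = 0$. Suppose that $M_d$ and $\varphi_d$ have been found for some $d \geq 4$. Minimize the weighted area $\int e^{\varphi_d}$ among integral cycles in $M_d$ which are Poincar\'e dual to $\theta_{d-3}$. Since $d \leq 7$, a minimizer is a sum of smooth, closed, oriented, stable hypersurfaces with integer multiplicities (see \cite{Federer}). The class $\xi \cup \beta \xi \cup \theta_1 \cup \hdots \cup \theta_{d-4}$ is non-zero on the minimizer, hence on one of its connected components. We call this component $M_{d-1}$. Let $v>0$ be the first eigenfunction of its weighted Jacobi operator, and put $\varphi_{d-1} = \varphi_d + \log v$. The curvature bound follows from Corollary \ref{descent}. \\

Apply Proposition \ref{decomposition} to $Y = M_3$. The number $\langle \xi \cup \beta \xi,[Y] \rangle$ is the sum of the corresponding numbers for the summands. A summand $\mathbb{RP}^3$ contributes zero because $p$ is odd. A summand $S^2 \times S^1$ contributes zero because its Bockstein homomorphism vanishes. Hence $\xi \cup \beta \xi \neq 0$ on one of the space forms $Y_j = S^3/\Gamma$.

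Let $P$ be a Sylow $p$-subgroup of $\Gamma$. Since $\Gamma$ acts freely and $p$ is odd, $P$ is cyclic. The covering $S^3/P \to S^3/\Gamma$ has degree prime to $p$, so $\beta \xi \neq 0$ on $S^3/P$. This means that the homomorphism $\xi: P \to \mathbb{Z}_p$ does not lift to $\mathbb{Z}_{p^2}$. Consequently, $P$ has order exactly $p$, and $\xi$ is injective on $P$.

Applying Proposition \ref{decomposition} to a generator of $P$, we obtain a closed curve $\alpha \subset Y \subset M$ with $\xi(\alpha) \neq 0$ and $\Lambda \, |\alpha|^2 \leq \frac{128\pi^4}{p}$. Theorem \ref{higher} is proved.

\section{Proof of Theorem \ref{toric} -- The construction of the metrics}

In this section, $p = F_{k+1}$ and $q = F_k$, where $F_1 = F_2 = 1$ are the first Fibonacci numbers and $k \geq 3$. We need a standard property of the associated lattice.

\begin{lemma}
\label{fibonacci}
Every $c \in \mathcal{L} \setminus \mathbb{Z}^2$ satisfies $|c_1 c_2| \geq \frac{1}{5p}$.
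\end{lemma}

\textbf{Proof.}
Write $c = (\frac{x}{p},\frac{y}{p})$ with $y = qx-pj$ and $x,j \in \mathbb{Z}$. Both $x$ and $y$ are non-zero, so we may assume that $|x| \leq \frac{p}{2}$. Let $\omega = \frac{\sqrt{5}-1}{2}$. Binet's formula gives $|q-p\omega| = \omega^{k+1} \leq \frac{1}{2p}$.

We claim that $|j-x\omega| \geq \frac{1}{3|x|}$. This is clear if $|j-x\omega| \geq \frac{1}{2}$. Otherwise, $|j+x\omega^{-1}| \leq \frac{1}{2} + \sqrt{5} \, |x| \leq 3|x|$, and the claim follows because $(j-x\omega)(j+x\omega^{-1}) = j^2+jx-x^2$ is a non-zero integer. Therefore,
\[|xy| \geq p \, |x| \, |j-x\omega| - x^2 \, |q-p\omega| \geq \frac{p}{3} - \frac{p}{8} > \frac{p}{5},\]
as required. \\

We parametrize $L(p,q)$ by
\[(z_1,z_2) = \Big ( \sin \frac{t}{2} \; e^{2\pi i x_1},\cos \frac{t}{2} \; e^{2\pi i x_2} \Big ),\]
where $t \in [0,\pi]$ and $(x_1,x_2) \in \mathbb{R}^2/\mathcal{L}$. Consider metrics of the form $dt^2 + a(t)^2 \, dx_1^2 + b(t)^2 \, dx_2^2$. With $A = (\log a)'$ and $B = (\log b)'$, the scalar curvature is
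\begin{equation}
\label{doubly.warped}
R = -2 \, (A+B)' - 2 \, (A^2+AB+B^2).
\end{equation}
Define $\varepsilon \in (0,\pi)$ by $\tan \frac{\varepsilon}{2} = p^{-\frac{\sqrt{3}}{2}}$. Then
\[\frac{3}{2} \, p^{-\frac{\sqrt{3}}{2}} \leq \varepsilon \leq \frac{4}{5} \qquad \text{and} \qquad \sin \varepsilon \geq \frac{3}{4} \, \varepsilon.\]
For $t \in [\varepsilon,\pi-\varepsilon]$, we put
\[a(t) = a_0 \, (\sin t)^{\frac{1}{3}} \, \Big ( \tan \frac{t}{2} \Big )^{\frac{1}{\sqrt{3}}}, \qquad b(t) = a_0 \, (\sin t)^{\frac{1}{3}} \, \Big ( \tan \frac{t}{2} \Big )^{-\frac{1}{\sqrt{3}}},\]
where the constant $a_0$ is determined by $a(\varepsilon) = 2\pi \sin \varepsilon$. Note that $b(\varepsilon) = p \, a(\varepsilon)$. For $t \in [0,\varepsilon]$, we put $a(t) = 2\pi \sin t$ and $b(t) = b(\varepsilon)$. For $t \in [\pi-\varepsilon,\pi]$, we put $a(t) = b(\pi-t)$ and $b(t) = a(\pi-t)$.

This defines a Lipschitz metric $g_0$ on $L(p,q)$, which is smooth away from the tori $t = \varepsilon$ and $t = \pi-\varepsilon$. The middle part is a time slice of one of the static metrics of Linet \cite{Linet} and Tian \cite{Tian}. Its effect is to lengthen the two core circles, in contrast to the drawstrings of Kazaras and Xu \cite{Kazaras-Xu}, which shorten a curve.

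\begin{lemma}
\label{systole.of.example}
We have $\sys(g_0) \geq \varepsilon$.
\end{lemma}

\textbf{Proof.}
Suppose that $\alpha$ is a non-contractible closed curve of length less than $\varepsilon$. Then $t$ varies by at most $\frac{\varepsilon}{2}$ along $\alpha$. On $[\varepsilon,\pi-\varepsilon]$, we have
\begin{equation}
\label{logarithmic.derivatives}
A = \frac{1}{3} \cot t + \frac{1}{\sqrt{3} \, \sin t}, \qquad B = \frac{1}{3} \cot t - \frac{1}{\sqrt{3} \, \sin t}.
\end{equation}
Hence $|A|,|B| \leq \frac{4}{3\varepsilon}$ there. So $a$ and $b$ change by at most a factor $2$ on any subinterval of length $\frac{\varepsilon}{2}$.

Suppose first that $\alpha$ lies in $\{\varepsilon \leq t \leq \pi-\varepsilon\}$. In this region, $\alpha$ represents a class $c \in \mathcal{L} \setminus \mathbb{Z}^2$, and $ab \geq a(\varepsilon) \, b(\varepsilon) = p \, a(\varepsilon)^2$. Evaluating $a$ and $b$ at a point of $\alpha$ and using Lemma \ref{fibonacci}, we obtain
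\[|\alpha| \geq \frac{1}{2} \, \sqrt{a^2 c_1^2 + b^2 c_2^2} \geq \frac{1}{2} \, \sqrt{2ab \, |c_1 c_2|} \geq \frac{a(\varepsilon)}{\sqrt{10}} > \varepsilon.\]

Otherwise, we may assume by symmetry that $\alpha$ lies in the solid torus $\{t \leq \frac{3\varepsilon}{2}\}$. There, $b \geq \frac{1}{2} \, b(\varepsilon)$. Since $\alpha$ is non-contractible, $\int_\alpha dx_2$ is a non-zero multiple of $\frac{1}{p}$. Thus
\[|\alpha| \geq \frac{b(\varepsilon)}{2p} = \pi \sin \varepsilon > \varepsilon.\]
Both cases contradict the choice of $\alpha$. \\

By (\ref{doubly.warped}) and (\ref{logarithmic.derivatives}), the metric $g_0$ has $R = \frac{2}{3}$ on the middle part and $R = 2$ on the two outer parts. At $t=\varepsilon$, the function $A+B$ jumps down from $\cot \varepsilon$ to $\frac{2}{3} \cot \varepsilon$, and it jumps down by the same amount at $t = \pi-\varepsilon$. So the right hand side of (\ref{doubly.warped}) is at least $\frac{2}{3}$ in the sense of distributions.

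The quadratic form $A^2+AB+B^2$ is convex. By Jensen's inequality, the lower bound $\frac{2}{3}$ is preserved when $\log a$ and $\log b$ are mollified in $t$. We mollify near $t = \varepsilon$ and $t = \pi-\varepsilon$, and interpolate back to the original functions by a fixed cutoff in a region where they are smooth. If the mollification parameter is small, the result is a smooth torus-invariant metric $g$ with $R \geq \frac{1}{2}$ and $g \geq \frac{4}{9} \, g_0$. Lemma \ref{systole.of.example} then gives $\sys(g) \geq p^{-\frac{\sqrt{3}}{2}}$. The first part of Theorem \ref{toric} is proved.

\section{Proof of Theorem \ref{toric} -- The upper bound}

Let $g$ be a torus-invariant metric on $L(p,q)$. Put $\ell = \sys(g)$ and $\Lambda = \inf R$; we may assume that $\Lambda>0$. On the complement of the two core circles, $g = dt^2 + g_t$. Here $t$ is the distance from the circle $\{z_1=0\}$, and $g_t$ is a family of translation-invariant metrics on $\mathbb{R}^2/\mathcal{L}$.

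Denote the principal curvatures of the level tori by $\frac{1}{2} \, (H \pm \sigma)$, where $\sigma \geq 0$. Formula (\ref{unweighted}) below gives $R = -2H' - \frac{3}{2} \, H^2 - \frac{1}{2} \, \sigma^2$. Therefore,
\begin{equation}
\label{riccati}
-H' \geq \frac{3}{4} \, H^2 + \frac{\Lambda}{2} + \frac{1}{4} \, \sigma^2 \geq \sigma \, \Big ( \frac{3}{4} \, H^2 + \frac{\Lambda}{2} \Big )^{\frac{1}{2}}.
\end{equation}
In particular, $H$ is strictly decreasing. It tends to $+\infty$ and $-\infty$ at the two core circles. Let $t_1<t_2$ be defined by $H(t_1) = \frac{2\pi}{\ell}$ and $H(t_2) = -\frac{2\pi}{\ell}$.

For a non-zero vector $c \in \mathbb{R}^2$, we define
\[E_t(c) = \frac{g_t(c,c)}{\text{\rm area}(\mathbb{R}^2/\mathcal{L},g_t)}.\]
Then $|\frac{d}{dt} \log E_t(c)| \leq \sigma$. Since $\mathbb{Z}^2$ has index $p$ in $\mathcal{L}$, we also have $E_t(e_1) \, E_t(e_2) \geq p^2$.

\begin{lemma}
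\label{ends}
We have $E_{t_1}(e_1) \leq \frac{2}{\sqrt{3}}$ and $E_{t_2}(e_2) \leq \frac{2}{\sqrt{3}}$.
\end{lemma}

\textbf{Proof.}
We measure lengths with $g_{t_1}$. Applying Proposition \ref{slice} to $\{t \leq t_1\}$ with $\varphi=0$, we find a meridian of length at most $\ell$. Hence $|e_1| \leq \ell$.

Complete $e_1$ to a basis $\{e_1,c\}$ of $\mathcal{L}$ with $|\langle c,e_1 \rangle| \leq \frac{1}{2} \, |e_1|^2$. Then $c \notin \mathbb{Z}^2$, so $|c| \geq \ell$. The component of $c$ orthogonal to $e_1$ therefore has length at least $\frac{\sqrt{3}}{2} \, \ell$. So the torus has area at least $\frac{\sqrt{3}}{2} \, \ell \, |e_1| \geq \frac{\sqrt{3}}{2} \, |e_1|^2$. This is the first inequality, and the second follows in the same way. \\

Let $x = \frac{\sqrt{6} \, \pi}{\ell \sqrt{\Lambda}}$. Integrating (\ref{riccati}) gives
\[\int_{t_1}^{t_2} \sigma \, dt \leq \int_{-2\pi/\ell}^{2\pi/\ell} \Big ( \frac{3}{4} \, H^2 + \frac{\Lambda}{2} \Big )^{-\frac{1}{2}} \, dH = \frac{4}{\sqrt{3}} \, \log \big ( x+\sqrt{1+x^2} \big ).\]
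Together with Lemma \ref{ends}, this implies
\[p^2 \leq E_{t_2}(e_1) \, E_{t_2}(e_2) \leq \frac{4}{3} \, \big ( x+\sqrt{1+x^2} \big )^{\frac{4}{\sqrt{3}}}.\]
Since $p \geq 3$, it follows that $x+\sqrt{1+x^2} \geq 2$. Hence $x \geq \frac{3}{4}$, and so $x+\sqrt{1+x^2} \leq 3x$. We conclude that
\[9x^2 \geq \Big ( \frac{3p^2}{4} \Big )^{\frac{\sqrt{3}}{2}} \geq \frac{3}{4} \, p^{\sqrt{3}}.\]
In other words, $\Lambda \ell^2 \leq 72\pi^2 \, p^{-\sqrt{3}}$. The second part of Theorem \ref{toric} is proved.

\appendix

\section{The weighted scalar curvature of a foliation}

\label{foliations}

In this appendix, we record a standard formula. Let $S$ be a manifold with a metric $g_S$, a function $\varphi$, and a positive function $u$. We define
\[\mathcal{S}(g_S,\varphi,u) = \mathcal{R}(g_S,\varphi + \log u) - |\nabla \log u|^2.\]

\begin{lemma}
\label{foliation.formula}
Let $g = u^2 \, dt^2 + g_t$ be a metric on the product of $S$ with an interval, and let $\varphi$ be a function on this product. Let $h$ and $\mathcal{H}$ be the second fundamental form and the weighted mean curvature of $S \times \{t\}$ with respect to $\nu = u^{-1} \partial_t$. Then
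\[\mathcal{R}(g,\varphi) = \mathcal{S}(g_t,\varphi,u) - 2u^{-1} \, \partial_t \mathcal{H} - \mathcal{H}^2 - |h|^2.\]
\end{lemma}

\textbf{Proof.}
Let $\Delta_t$ and $\nabla^t$ refer to the metric $g_t$. The Gauss equation and the variation formula for the mean curvature give
\begin{equation}
\label{unweighted}
R_g = R_{g_t} - 2u^{-1} \, \Delta_t u - 2u^{-1} \, \partial_t H - H^2 - |h|^2.
\end{equation}
With $\varphi_\nu = u^{-1} \partial_t \varphi$, we have $|\nabla \varphi|^2 = |\nabla^t \varphi|^2 + \varphi_\nu^2$ and
\[\Delta \varphi = \Delta_t \varphi + \langle \nabla^t \log u,\nabla^t \varphi \rangle + u^{-1} \, \partial_t \varphi_\nu + H \varphi_\nu.\]
Substituting these identities into the definition of $\mathcal{R}$ yields the formula. \\

Let $\Sigma$ be a two-sided hypersurface with $\mathcal{H} = 0$. Under a normal variation with speed $v$, the derivative of $\mathcal{H}$ is
\[\mathbb{L} v = -\Delta_\Sigma v - \langle \nabla^\Sigma \varphi,\nabla^\Sigma v \rangle - \big ( \Ric(\nu,\nu) + |h|^2 - (D^2 \varphi)(\nu,\nu) \big ) \, v.\]
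We call $\mathbb{L}$ the weighted Jacobi operator.

\begin{corollary}
\label{descent}
Suppose that $v>0$ and $\mathbb{L} v \geq 0$. Then, at each point of $\Sigma$,
\[\mathcal{R}(g|_\Sigma,\varphi + \log v) \geq \mathcal{S}(g|_\Sigma,\varphi,v) \geq \mathcal{R}(g,\varphi).\]
\end{corollary}

\textbf{Proof.}
Near an interior point of $\Sigma$, choose a function $t$ with $t=0$ and $\nabla t = v^{-1} \nu$ on $\Sigma$. Using the gradient lines of $t$ as coordinate lines, we can write $g = u^2 \, dt^2 + g_t$ with $u = v$ on $\Sigma$. Along $\Sigma$, we have $\mathcal{H} = 0$ and $\partial_t \mathcal{H} = \mathbb{L} v \geq 0$. The assertion follows from Lemma \ref{foliation.formula}, and it extends to $\partial \Sigma$ by continuity.

\section{Capping off stable minimal spheres}

The construction in this appendix is a weighted variant of the collar construction of Mantoulidis and Schoen \cite{Mantoulidis-Schoen}.

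\begin{proposition}
\label{capping}
Let $Y$ be a closed three-manifold with $\mathcal{R}(g,\varphi) \geq \Lambda > 0$. Let $X$ be a compact, connected three-manifold, and let $\iota: X \to Y$ be an immersion. Suppose that each component of $\partial X$ is a sphere which is minimal and stable with respect to $e^\varphi g$. Let $\hat{X}$ be obtained by attaching a ball to each of these spheres. Given $\varepsilon \in (0,\Lambda)$ and $\ell_0>0$, there are a metric $\hat{g}$ and a function $\hat{\varphi}$ on $\hat{X}$, and an extension of $\iota$ to a collar neighborhood $X'$ of $X$ in $\hat{X}$, such that:
\begin{itemize}
\item[(i)] $\mathcal{R}(\hat{g},\hat{\varphi}) \geq \Lambda-\varepsilon$ on $\hat{X}$.
\item[(ii)] $\hat{g} \geq \iota^* g$ on $X'$.
\item[(iii)] Every non-contractible closed curve in $(\hat{X},\hat{g})$ of length at most $\ell_0$ lies in $X'$.
\end{itemize}
\end{proposition}

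\textbf{Proof.}
On $X$, we use the pull-backs of $g$ and $\varphi$. The boundary spheres are treated one at a time. Let $S$ be one of them, and let $v>0$ be the first eigenfunction of its weighted Jacobi operator.

Extend $\iota$ to an immersion of an exterior collar $S \times [0,t_0]$. As in the proof of Corollary \ref{descent}, we can arrange that $\iota^* g = u^2 \, dt^2 + g_t$ with $u = v$ at $t=0$. At $t=0$, we have $\mathcal{H} = 0$, $\partial_t \mathcal{H} \geq 0$, and $\mathcal{S} \geq \Lambda$. Hence
\[u^{-1} \, \mathcal{H} \geq -Ct^2 \qquad \text{and} \qquad \mathcal{S}(g_t,\varphi,u) \geq \Lambda - Ct\]
on the collar, for some constant $C>0$. Put $\Lambda' = \Lambda - \frac{\varepsilon}{2}$, and fix $\delta>0$ with $3\delta < \min \{t_0,1\}$ and $6C\delta < \varepsilon$. Then $\mathcal{S} > \Lambda'$ for $0 \leq t \leq 3\delta$.

We next connect the data to a round sphere. By uniformization, $g_{3\delta} = e^{2\phi} \bar{g}$, where $\bar{g}$ is a metric of constant curvature $1$ on $S$. For arbitrary $\phi$, $\varphi$, and $u$, we have
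\begin{align*}
e^{2\phi} \, \big ( \mathcal{S}(e^{2\phi} \bar{g},\varphi,u) - \Lambda' \big )
&= 2 - 2 \, \Delta_{\bar{g}} (\phi + \varphi + \log u) - \Lambda' e^{2\phi} \\
&- |d(\varphi + \log u)|_{\bar{g}}^2 - |d\log u|_{\bar{g}}^2.
\end{align*}
The right hand side is concave in $(\phi,\varphi,\log u)$. It is positive for the triple $(\log \rho,0,0)$ if the constant $\rho>0$ is small. So the inequality $\mathcal{S} > \Lambda'$ holds along the line segment from the data at $t=3\delta$ to this triple.

After reparametrizing, we obtain a smooth family $(g_t,\varphi,u)$, $t \in [0,1]$, with $\mathcal{S} > \Lambda'$. It agrees with the original family for $t \leq 2\delta$, and it equals $(\rho^2 \bar{g},0,1)$ near $t=1$. Let $\mathcal{R}$ and $\mathcal{H}$ now refer to the metric $u^2 \, dt^2 + g_t$ and the weight $\varphi$ on $S \times [0,1]$.

Given $\tau \in (0,1)$, choose a smooth function $w: [0,1] \to [\tau^2,1]$ such that $w=1$ near $t=0$, $w = \tau^2$ for $t \geq \delta$, and $-\frac{2}{\delta} \leq w' \leq 0$. We define
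\[\hat{g} = w(t)^{-1} \, u^2 \, dt^2 + g_t, \qquad \hat{\varphi} = \varphi.\]
This leaves $\mathcal{S}$ unchanged, and multiplies $\mathcal{H}$ and $|h|$ by $\sqrt{w}$. By Lemma \ref{foliation.formula},
\[\mathcal{R}(\hat{g},\hat{\varphi}) = (1-w) \, \mathcal{S} + w \, \mathcal{R} - w' \, u^{-1} \, \mathcal{H}.\]
For $t \leq \delta$, the right hand side is at least $\Lambda' - 2C\delta \geq \Lambda-\varepsilon$. For $t \geq \delta$, it equals $\mathcal{S} + \tau^2 \, (\mathcal{R}-\mathcal{S})$, which is at least $\Lambda-\varepsilon$ if $\tau$ is small.

Near $t=1$, the metric $\hat{g}$ is a round cylinder of radius $\rho$, and $\hat{\varphi} = 0$. We close it up with a rescaled copy of a fixed metric of positive scalar curvature on the ball which is cylindrical near the boundary. If $\rho$ was chosen small enough, this cap has scalar curvature at least $\Lambda$. This proves (i).

Let $X'$ be the union of $X$ and the collars $S \times [0,2\delta]$. Property (ii) holds because $w \leq 1$. If $\tau$ is small, the $\hat{g}$-distance between $S \times \{\delta\}$ and $S \times \{2\delta\}$ exceeds $\ell_0$. The complement of $X$ in $\hat{X}$ is a disjoint union of balls, so every non-contractible closed curve meets $X$. If its length is at most $\ell_0$, it cannot leave $X'$. This proves (iii).

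\end{document}
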